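\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title[Rayleigh's conjecture in the hyperbolic space]
{Rayleigh's conjecture for clamped plates in hyperbolic spaces of dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the hyperbolic form of Rayleigh's conjecture in every dimension $n\geqslant4$: among open subsets of $\Hy^n$ of given volume, geodesic balls minimize the first eigenvalue of the clamped bi-Laplacian. There is no restriction on the volume. We then show that balls are the only minimizers among bounded smooth domains. The proof applies hyperbolic symmetrization twice, once to the eigenfunction and once to a function built from the eigenfunction and its gradient.
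\end{abstract}

\maketitle

\section{Introduction}

Isoperimetric inequalities for eigenvalues are among the oldest applications of symmetrization. For second order operators the method is well understood, and it gives the Faber--Krahn inequality in all space forms. Fourth order operators are harder, because rearrangement does not preserve $W^{2,2}$ and first eigenfunctions may change sign. The basic example is the vibrating clamped plate
\[
\Delta^2u=\Gamma u\ \text{ in }\Omega,\qquad u=|\nabla u|=0\ \text{ on }\partial\Omega,
\]
whose fundamental tone is
\[
\Gamma(\Omega)=\inf_{u\in C_0^\infty(\Omega)\setminus\{0\}}\frac{\int_\Omega(\Delta u)^2}{\int_\Omega u^2}.
\]
Throughout, $\Omega^\sharp$ denotes a ball with the same volume as $\Omega$.

\subsection{Rayleigh's conjecture on $\R^n$}

Rayleigh \cite{Ray} predicted that the disk has the lowest tone among clamped plates of given area. In dimension $n$ the conjecture reads
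\begin{equation}\label{RE}
\Gamma(\Omega)\geqslant\Gamma(\Omega^\sharp),\qquad\Omega\subset\R^n.\tag{R${}^{\R}$}
\end{equation}
Szeg\H o \cite{Sze} proved it when the first eigenfunction has one sign. Talenti \cite{Tal81} symmetrized the positive and negative parts separately, which leads to a problem on two balls. Along these lines \eqref{RE} was proved by Nadirashvili \cite{Nad} for $n=2$ and by Ashbaugh and Benguria \cite{AB} for $n=2,3$; see \cite{BL} for a simpler planar proof and a recent survey. For $n\geqslant4$ the two-ball problem gives only a non-sharp constant \cite{AL}.

Very recently Suragan \cite{Sur} and Dai, Sun and Zhang \cite{DSZ} settled $n=4,5$. They compare $\Gamma(\Omega)$ with the first Dirichlet eigenvalue by means of a homogeneous function of $u$ and $|\nabla u|$. An obstruction to this transformation in dimension six is identified in \cite{DSZ}.

\subsection{Rayleigh's conjecture on $\Hy^n$}

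Let $\Hy^n$ be the hyperbolic space of curvature $-1$. Symmetrization for higher order operators on $\Hy^n$ was developed by Ng\^o and Nguyen \cite{NN}. They apply the hyperbolic isoperimetric inequality to level sets, as in Talenti's comparison principle \cite{Tal76}, iterate the result, and are left with one-dimensional inequalities for rearrangements and their maximal functions. The iteration is suited to Navier boundary conditions and does not detect the clamping condition $\nabla u=0$.

The clamped plate was studied by Krist\'aly \cite{Kri20}, who proved
\begin{equation}\label{RH}
\Gamma(\Omega)\geqslant\Gamma(\Omega^\sharp),\qquad\Omega\subset\Hy^n,\tag{R${}^{\Hy}$}
\end{equation}
for $n=2,3$ and domains of sufficiently small volume; see \cite{Kri22} for positive curvature. His proof uses the two-ball problem. Since $\Hy^n$ has no dilations, each volume is a separate problem. To our knowledge, \eqref{RH} was not known for any volume when $n\geqslant4$.

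\subsection{Main results}

We prove \eqref{RH} in all these dimensions.

\begin{theorem}\label{main}
Let $n\geqslant4$ and let $\Omega\subset\Hy^n$ be a nonempty open set of finite volume. Then $\Gamma(\Omega)\geqslant\Gamma(\Omega^\sharp)$.
\end{theorem}

The value $\Gamma(\Omega^\sharp)$ is determined by radial solutions of $\Delta f=\pm k^2f$; see Subsections \ref{ss:ball} and \ref{ss:end}. Our second result concerns equality.

\begin{theorem}\label{rigid}
Let $n\geqslant4$ and let $\Omega\subset\Hy^n$ be a bounded smooth domain with $\Gamma(\Omega)=\Gamma(\Omega^\sharp)$. Then $\Omega$ is a geodesic ball.
\end{theorem}

The Euclidean inequality is the limit of small volumes.

\begin{corollary}\label{euclid}
Inequality \eqref{RE} holds for all open sets of finite volume when $n\geqslant4$.
\end{corollary}

Our argument does not cover $\Hy^2$ and $\Hy^3$, where the case of large volumes remains open.

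As in \cite{NN}, we use the isoperimetric inequality on level sets more than once and end with a one-dimensional problem. However, the second function that we symmetrize is not $\Delta u$ but
\[
P=\tfrac12|\nabla u|^2+C(|u|),
\]
where $C$ is constructed from the rearrangement of $u$. This function vanishes on $\partial\Omega$ because of clamping, and it is insensitive to the sign of $u$. Expressions of this form are classical in the theory of maximum principles \cite{Spe}. The idea of combining a function of $(u,|\nabla u|)$ with the Hessian form of the plate energy appears in \cite{Sur,DSZ}.

Two difficulties remain. First, Bochner's formula produces the negative term $-(n-1)|\nabla u|^2$. We absorb it by applying the sharp $L^2$ Michael--Simon inequality of Case and Mengesha \cite{CM} on each level set of $u$; this requires $n\geqslant4$. Second, $P$ and $|u|$ order the points of $\Omega$ differently. This leads to a Hardy inequality with a rearranged weight, whose loss is paid for by a gain in the Hardy--Littlewood inequality. There we average the reciprocal weight over level sets, following Alvino and Trombetti \cite{AT}.

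Section \ref{s:prel} collects facts on rearrangements, on the clamped ball and on hypersurfaces. Theorem \ref{main} is proved in Section \ref{s:main}. Theorem \ref{rigid} and Corollary \ref{euclid} are proved in Section \ref{s:eq}.

\section{Preliminaries}\label{s:prel}

From now on $n\geqslant4$ and $d=n-1$. With $B_r$ a geodesic ball of radius $r$, we write
\[
\psi=\sinh r,\quad\eta=\coth r,\quad h=\frac d{\psi^2},\quad J=|\partial B_r|=|\Sp^d|\psi^d,\quad V=|B_r|,\quad b=\frac VJ.
\]
Thus $J'=d\eta J$, $d\eta'=-h$, $h'=-2\eta h$, $d\eta^2=d+h$ and $b'=1-d\eta b$. Integrals over subsets of $\Hy^n$ or over hypersurfaces are taken with respect to the Riemannian measure.

\subsection{Rearrangement in $\Hy^n$}

A set of volume $V(r)$ has perimeter at least $J(r)$, with equality only for balls; see \cite{BDS}.

Let $|\Omega|=V(\rho)$. We call $\sigma:\Omega\to[0,\rho]$ a \emph{radius function} if it pushes the volume measure forward to $J\,dr$. By Ryff's theorem \cite{Ryf}, each measurable $f\geqslant0$ equals $f^\sharp\circ\sigma$ a.e.\ for some radius function $\sigma$, where $f^\sharp$ is the non-increasing radial rearrangement. If $f$ is bounded, $\tau$ is any other radius function, and $F$ is bounded and non-decreasing, then the Hardy--Littlewood inequality gives
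\begin{equation}\label{HL}
\int_\Omega F(\sigma)f\leqslant\int_\Omega F(\tau)f.
\end{equation}
We use the level set argument of \cite{Tal76,NN} in the following form.

\begin{lemma}\label{level}
Let $P\geqslant0$ be Lipschitz on $\Hy^n$ and vanish outside $\Omega$, with $P=P^\sharp\circ\sigma$ in $\Omega$. Let $m\in C^1([0,\rho])$ be non-negative with $m(0)=0$, and put $M=(mJ)'/J$. Then
\[
\int_\Omega m(\sigma)|\nabla P|\geqslant\int_\Omega M(\sigma)P.
\]
\end{lemma}

\begin{proof}
Define $\sigma_t$ by $V(\sigma_t)=|\{P>t\}|$. We have $\sigma(x)=\sigma_{P(x)}$ a.e.\ outside the countably many level sets of positive volume, and $\nabla P=0$ a.e.\ on those. By the coarea formula and the isoperimetric inequality, the left side is at least
\[
\int_0^\infty m(\sigma_t)J(\sigma_t)\,dt=\int_0^\infty\int_{\{P>t\}}M(\sigma)\,dt=\int_\Omega M(\sigma)P.\qedhere
\]
\end{proof}

\subsection{The clamped ball}\label{ss:ball}

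Fix $k>d/2$. Let $j,i$ be the smooth radial solutions of
\[
\Delta j=-k^2j,\qquad\Delta i=k^2i,\qquad j(0)=i(0)=1.
\]
Then $i,i'>0$ on $(0,\infty)$, and $j$ oscillates. Let $R_0<R_1$ be the first positive zeros of $j$ and $j'$. Since $(J(ji'-ij'))'=2k^2Jij$, the function $ji'-ij'$ is positive on $(0,R_0]$ and negative at $R_1$. It has exactly one zero $R=R(k)$ in $(0,R_1)$, and this zero is simple. Hence $R(k)$ is continuous. We have $R_0\to\infty$ as $k\downarrow d/2$ and $R_1\to0$ as $k\to\infty$, so $R(k)$ takes every positive value.

Put $\kappa=-j(R)/i(R)=-j'(R)/i'(R)>0$ and
\[
U=j+\kappa i,\qquad G=-U',\qquad Z=(\Delta U)'.
\]
Then $\Delta^2U=k^4U$ and $U(R)=U'(R)=0$, so that
\begin{equation}\label{upper}
\Gamma(B_{R(k)})\leqslant k^4.
\end{equation}

The function $\chi=-\kappa i'/j'$ satisfies $\chi(R)=1$ and $(\log\chi)'=k^2(ij)'/(i'j')$. We claim that $(ij)'<0$ on $(0,R_1)$. This is clear on $[R_0,R_1)$, and on $(0,R_0)$ it follows from
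\[
\big(J(ij)'/(ij)\big)'=-J\big((i'/i)^2+(j'/j)^2\big)<0.
\]
Thus $\chi$ increases. Since $G=-j'(1-\chi)$ and $Z=-k^2j'(1+\chi)$, the functions $U,G,Z$ are positive on $(0,R)$, and
\begin{equation}\label{zeta}
\zeta:=\frac ZG=k^2\frac{1+\chi}{1-\chi}\ \text{ is increasing},\qquad\zeta_0:=\zeta(0)>k^2>\frac{d^2}4.
\end{equation}
Moreover $G'(R)=-2k^2\kappa\,i(R)<0$, and
\begin{equation}\label{odes}
\begin{gathered}
G''+d\eta G'-hG=-Z,\qquad Z''+d\eta Z'-hZ=-k^4G,\\
b''+d\eta b'-hb=0,\qquad (JZ)'=k^4JU.
\end{gathered}
\end{equation}
We shall also need
\[
m=\frac1r-\frac{G'}G,\qquad M=m'+d\eta m,\qquad\beta=\frac{2m-d\eta}r+h,\qquad p=\frac GU.
\]
These are smooth on $[0,R)$, with $m,p$ odd and $M,\beta$ even. From \eqref{odes} and the definitions,
\begin{equation}\label{ricc}
M-m^2=\zeta-\beta,\qquad\Big(\frac pr\Big)'=\frac pr\,(p-m).
\end{equation}

\subsection{Some auxiliary inequalities}

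The next three propositions are proved in Subsection \ref{ss:proofs}.

\begin{proposition}\label{pb}
The function $b$ is concave and non-decreasing, $b'\leqslant1/n$, and
\[
\frac1r-\frac{b'}b\leqslant\frac d2\Big(\eta-\frac1r\Big).
\]
\end{proposition}

\begin{proposition}\label{pmono}
On $(0,R)$ the following hold.
\begin{enumerate}
\item[(i)] $m$ is positive and increasing.
\item[(ii)] $\beta$ is non-decreasing.
\item[(iii)] $\Theta:=p/(\zeta b)$ is non-decreasing. Consequently,
\begin{equation}\label{pbounds}
p\geqslant\frac{k^4}{\zeta_0^2}\,\zeta b,\qquad m-p\leqslant\frac d2\Big(\eta-\frac1r\Big).
\end{equation}
\end{enumerate}
\end{proposition}

The third is a consequence of the sharp $L^2$ Michael--Simon inequality \cite{CM}.

\begin{proposition}\label{pMS}
Let $\Sigma\subset\Hy^n$ be a closed embedded hypersurface, not necessarily connected, and let $H$ be the average of its principal curvatures. For $f\in C^\infty(\Sigma)$,
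\[
\int_\Sigma\Big(\frac4d|\nabla f|^2+(H^2-1)f^2\Big)\geqslant\Big(\frac{|\Sp^d|}{|\Sigma|}\Big)^{2/d}\int_\Sigma f^2.
\]
\end{proposition}

\subsection{Proofs of Propositions \ref{pb}, \ref{pmono} and \ref{pMS}}\label{ss:proofs}

\begin{proof}[\bf Proof of Proposition \ref{pb}]
From $(J\tanh r)'\leqslant nJ$ we get $n\eta b\geqslant1$. Differentiating the equation for $b$ in \eqref{odes} gives $(Jb'')'=2hJ(1-n\eta b)\leqslant0$. So $b$ is concave, and being positive it is non-decreasing. Also $b'(0)=1/n$.

The last inequality is equivalent to $b\leqslant1/X$, where $X=\frac d2\eta+(1+\frac d2)/r$. Since $\psi^{-2}\geqslant r^{-2}-1/3$,
\[
d\eta X-X'-X^2=\frac{d^2}4+\frac{d(d+2)}4\Big(\frac1{\psi^2}-\frac1{r^2}\Big)\geqslant\frac{d(d-1)}6\geqslant0.
\]
This says that $(J/X)'\geqslant J$, and we integrate from $0$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{pmono}]
Put $z=d\eta-2m$, so that $\beta=h-z/r$. The first identity in \eqref{ricc} becomes
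\begin{equation}\label{mz}
4m'=z^2+\frac{4z}r+4\zeta-d^2-(d+4)h.
\end{equation}

(i) At $r=0$, \eqref{ricc} gives $(n+2)m'(0)=\zeta_0+2d/3>0$. Suppose that $m'$ has a first zero $r$. There $m>0$ and $m''\leqslant0$, while differentiating \eqref{mz} gives
\[
m''=\zeta'-\frac z{r^2}+h\Big(m+2\eta-\frac1r\Big).
\]
This is positive if $z\leqslant0$, so $z>0$. By \eqref{mz} and \eqref{zeta}, $z^2+4z/r\leqslant d(d+4)/\psi^2$. Hence $z\leqslant d/\psi$ and $z\leqslant(d+4)rh/4$. The first bound gives $m\geqslant\frac d2\tanh\frac r2$, and so
\[
\frac{m''}h\geqslant\frac d2\tanh\frac r2+2\eta-\frac1r-\min\Big\{\frac\psi{r^2},\frac{d+4}{4r}\Big\}.
\]
For $r\leqslant2$ we have $\psi/r^2\leqslant1/r+r/4$, $2\eta-1/r>1/r$ and $\frac d2\tanh\frac r2\geqslant r/4$. For $r\geqslant2$ we have $2\eta-1/r>1$ and $\frac d2\tanh\frac r2\geqslant d/8$. In both cases $m''>0$, a contradiction.

(ii) From \eqref{mz} and $z'=-h-2m'$,
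\[
2r\beta'=z^2-6\beta+4\zeta-d^2\eta^2-4h(r\eta-1).
\]
Differentiate this and use $z'=z/r-2r\eta h-r\beta'$. We obtain
\begin{multline*}
2r\beta''+(8+2rz)\beta'\\
=\frac2r(z-r^2\eta h)^2+2d\eta h\Big(1-\frac{r^3\cosh r}{\sinh^3r}\Big)+4\zeta'-4\big(h(r\eta-1)\big)'.
\end{multline*}
Every term on the right is non-negative. Indeed, $\cosh r\leqslant(\sinh r/r)^3$ is Lazarevi\'c's inequality, and $h(r\eta-1)$ is the product of the positive decreasing functions $dr^2/\psi^2$ and $(r\eta-1)/r^2=\sum_{l\geqslant1}2/(r^2+\pi^2l^2)$. Therefore $r^4\psi^d\exp(-2\int_0^rm)\,\beta'$ is non-decreasing. It vanishes at $0$, so $\beta'\geqslant0$.

(iii) By (i), $G$ is log-concave, so $p=G/\int_r^RG$ is increasing. Let
\[
\overline U=\frac Z{k^4b}=\frac1V\int_0^rUJ\,dr
\]
be the maximal function of $U$, and put
\[
\mu_1=-\Big(\log\frac Gb\Big)',\qquad\mu_2=-\Big(\log\frac Zb\Big)',\qquad\lambda=1-\frac U{\overline U}=b\mu_2.
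\]
We have $V(\overline U-U)=\int_0^rbp\,UJ\,dr\leqslant bp\,V\overline U$. Hence $0\leqslant\lambda\leqslant bp$ and $\lambda'=(1-\lambda)(bp-\lambda)/b\geqslant0$. Together with Proposition \ref{pb}, this shows that
\[
F:=1+b'-\frac54\lambda+\frac{\lambda^2}{4bp}
\]
is non-increasing.

Since $\Theta=G^2/(UZb)$, we have $D:=(\log\Theta)'=p-2\mu_1+\mu_2$. By \eqref{odes},
\begin{gather*}
p'=p\Big(p-\mu_1+\frac{b'}b\Big),\qquad
\mu_1'=\mu_1^2-\frac{1+b'}b\mu_1+\zeta,\\
\mu_2'=\mu_2^2-\frac{1+b'}b\mu_2+\frac{k^4}\zeta.
\end{gather*}
Substitute $\mu_1=(p+\mu_2-D)/2$ and use $p/b=\zeta\Theta$, $\mu_2=\lambda/b$ and $k^4/\zeta=\zeta\Theta(1-\lambda)$. The result is
\begin{equation}\label{Deq}
D'=\Big(\frac32p+\mu_2-\frac D2-\frac{1+b'}b\Big)D+2\zeta(\Theta F-1).
\end{equation}
Taylor expansion of $G^2/U$ at $R$, using \eqref{odes}, gives
\[
D(R^-)=\frac{2Z(R)}{3|G'(R)|}+\frac{d\eta(R)}3-\frac{b'(R)}{b(R)}>0,
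\]
because $b'/b=d\eta\,b'/(1-b')\leqslant d\eta/3$. Also $D(0)=0$.

Suppose that $(r_1,r_2)$ is a maximal interval on which $D<0$. Then $r_2<R$, $D(r_1)=D(r_2)=0$ and $D'(r_2)\geqslant0$, so $\Theta F\geqslant1$ at $r_2$. On $(r_1,r_2)$ the function $\Theta$ decreases, and $F$ is positive and non-increasing. Hence $\Theta F>1$ there. Integrating \eqref{Deq} from $r_1$ now gives $D>0$, a contradiction. (If $r_1=0$, the integrating factor is of order $r^{n+1}$ at $0$.)

Thus $\Theta\geqslant\Theta(0)=k^4/\zeta_0^2$, which is the first bound in \eqref{pbounds}. Moreover $p/b=\zeta\Theta$ increases, that is, $m-p\leqslant1/r-b'/b$. Proposition \ref{pb} gives the second bound.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{pMS}]
Let $q=2d/(d-2)$ and $a=4/(d(d-2))\leqslant4/d$. By H\"older's inequality it is enough to prove
\begin{equation}\label{MS}
Q(f):=\int_\Sigma\big(a|\nabla f|^2+(H^2-1)f^2\big)\geqslant|\Sp^d|^{2/d}\|f\|_q^2.
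\end{equation}
This inequality is due to Case and Mengesha \cite{CM}, who adapt an argument of Frank and Lieb \cite{FL}. We include a proof along those lines. We may assume that $\Sigma$ is connected.

By the Gauss equation, $d(d-1)Q$ is the quadratic form of the conformal Laplacian of $\Sigma$ plus the squared norm of the trace-free second fundamental form. Hence $Y=\inf Q(f)/\|f\|_q^2$ is invariant under conformal changes of the ambient metric. We may therefore regard $\Sigma$ as a hypersurface of $\Sp^n\subset\R^{n+1}$, with $H^2-1$ replaced by $H^2+1$.

Suppose that $Y<|\Sp^d|^{2/d}$. By Aubin's theorem \cite{Aub}, there is a smooth minimizer $f>0$ with $\|f\|_q=1$. After a M\"obius transformation, $\int x_lf^q=0$ for all coordinate functions $x_l$ (Hersch's lemma; see \cite{LY}). The second variation then gives $Q(x_lf)\geqslant(q-1)Y\int x_l^2f^q$. Summing over $l$,
\[
Y+ad\int_\Sigma f^2\geqslant(q-1)Y.
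\]
Since $ad=q-2$, this reads $\int f^2\geqslant Y=Q(f)$. Hence $f$ is constant, $H=0$ and $Y=|\Sigma|^{2/d}$. But a closed minimal hypersurface of $\Sp^n$ has area at least $|\Sp^d|$, by the monotonicity formula for the cone over it. This is a contradiction.
\end{proof}

\section{Rayleigh's inequality in $\Hy^n$: Proof of Theorem \ref{main}}\label{s:main}

Fix $k>d/2$ and $R=R(k)$. Until Subsection \ref{ss:end}, $\Omega$ is a bounded, connected, smooth domain with $|\Omega|=V(\rho)$ and $\rho<R$. In particular the functions $\zeta,m,M,\beta,p$ are smooth on $[0,\rho]$. Let $u$ be a first eigenfunction of $\Omega$. It is smooth on $\overline\Omega$ and real analytic in $\Omega$, so its level sets and its critical set have volume zero.

\subsection{Level sets and two key lemmas}

Put $w=|u|$ and $g=|\nabla u|$, both extended by zero. Let $v=w^\sharp$, and define the radius function $\tau$ by $V(\tau(x))=|\{w>w(x)\}|$. Then $w=v(\tau)$, the function $v$ is continuous and strictly decreasing, and $v(\rho)=0$.

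By Sard's theorem and the coarea formula, the radii $r$ for which $v(r)$ is a regular value of $w$ form an open set of full measure. For such $r$, the set $\Sigma_r=\{w=v(r)\}$ is a closed hypersurface, and
\[
\xi(r):=-v'(r)=J(r)\Big(\int_{\Sigma_r}\frac1g\Big)^{-1},\qquad\vartheta(r):=\frac{J(r)}{|\Sigma_r|}\in(0,1].
\]
In particular $\xi\leqslant\max g$. As $v$ maps the remaining radii to a null set, $v$ is Lipschitz. We define level averages by
\[
\langle f\rangle(r)=\frac{\xi}{J}\int_{\Sigma_r}\frac fg,\qquad\text{so that}\qquad\int_\Omega f=\int_0^\rho\langle f\rangle J\,dr.
\]
Set $\bar g=\langle g^2\rangle^{1/2}$ and $\varphi=J^{-1}\int_{\Sigma_r}g$. Then
\begin{equation}\label{avg}
\vartheta\langle g\rangle=\xi,\qquad\bar g^2=\xi\varphi,\qquad\xi\leqslant\bar g\leqslant\varphi,\qquad J\varphi=\int_{\{\tau<r\}}(-\Delta w).
\end{equation}
Here and below $\Delta w=\operatorname{sign}(u)\Delta u$. In integrals over $\Omega$ we write $\vartheta$ for $\vartheta(\tau)$.

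Given another radius function $\sigma$, put
\[
N(r)=\int_{\{\tau<r\}}\big(\zeta(\sigma)-\zeta(\tau)\big),\qquad
\mathcal Q_\sigma=\int_\Omega\zeta(\sigma)\vartheta^2g^2+2\int_0^\rho\frac pr\,v\xi N\,dr.
\]
Note that $N\geqslant0$ by \eqref{HL}.

\begin{lemma}\label{energy}
There is a radius function $\sigma$ such that
\[
\int_\Omega(\Delta u)^2\geqslant\mathcal Q_\sigma+\int_\Omega(1-\vartheta^2)g^2.
\]
\end{lemma}

\begin{lemma}\label{hardy}
For every radius function $\sigma$ we have $\mathcal Q_\sigma\geqslant k^4\int_\Omega u^2$.
\end{lemma}

\subsection{Proof of Lemma \ref{energy}}

We proceed in four steps.

\smallskip\noindent\textbf{Step 1: The function $P$.}
Define on $[0,\rho]$
\[
I(r)=\int_r^\rho\frac{m(t)}t\xi(t)\,dt,\qquad c(r)=I(r)+\max_{t\in[r,\rho]}\Big(\frac{p(t)v(t)}t-I(t)\Big).
\]
Then $c$ is Lipschitz, $c(\rho)=0$, and
\begin{equation}\label{cdef}
c\geqslant\frac{pv}r,\qquad-c'=\frac mr\xi+s\quad\text{with } s\geqslant0.
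\end{equation}
The maximum is locally constant where $c>pv/r$. So, by \eqref{ricc}, at almost every point where $s>0$,
\begin{equation}\label{contact}
rc=pv,\qquad s=\frac{m-p}r\,(rc-\xi).
\end{equation}
Define $C\in C^1$ by $C(v(r))=\int_r^\rho c\,\xi\,dr$, so that $C'(w)=c(\tau)$, and set
\[
P=\tfrac12g^2+C(w).
\]
Since $u$ and $\nabla u$ vanish on $\partial\Omega$, the function $P$ is Lipschitz on $\Hy^n$ and vanishes outside $\Omega$. Choose a radius function $\sigma$ with $P=P^\sharp\circ\sigma$.

Where $w$ and $g$ are positive, let $\nu=-\nabla w/g$ and write $\nabla g=a\nu+\nabla_Tg$ with $\nabla_Tg\perp\nu$. Let $H=(\operatorname{div}\nu)/d$ be the mean curvature of the level set. With $c=c(\tau)$,
\begin{gather*}
|D^2u|^2\geqslant a^2+2|\nabla_Tg|^2+dg^2H^2,\qquad-\Delta w=a+dgH,\\
\nabla P=g\big((a-c)\nu+\nabla_Tg\big).
\end{gather*}
Bochner's formula $\int(\Delta u)^2=\int(|D^2u|^2-dg^2)$ therefore yields
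\begin{equation}\label{boch}
\begin{split}
\int_\Omega(\Delta u)^2\geqslant{}&\int_\Omega\frac{|\nabla P|^2}{g^2}+\int_\Omega\big(2c\,(-\Delta w)-c^2\big)\\
&+\int_\Omega\big(|\nabla_Tg|^2+dg^2H^2-2d\,c\,gH-dg^2\big).
\end{split}
\end{equation}

\smallskip\noindent\textbf{Step 2: Symmetrization of $P$.}
Pointwise, $|\nabla P|^2/g^2\geqslant2m(\sigma)|\nabla P|-m(\sigma)^2g^2$. By Lemma \ref{level} and \eqref{ricc},
\begin{align*}
\int_\Omega\frac{|\nabla P|^2}{g^2}&\geqslant\int_\Omega\big(2M(\sigma)P-m(\sigma)^2g^2\big)\\
&=\int_\Omega\big(\zeta(\sigma)g^2-2\beta(\sigma)P+2(\zeta+m^2)(\sigma)\,C(w)\big).
\end{align*}
Now $P$ is a non-increasing function of $\sigma$, and $C(w)$ is a non-increasing function of $\tau$. By \eqref{HL} and Proposition \ref{pmono}, replacing $\beta(\sigma)$ by $\beta(\tau)$ and $m(\sigma)^2$ by $m(\tau)^2$ does not increase the last integral. Thus it is at least
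\[
\int_\Omega\Big(\zeta(\sigma)g^2-\beta(\tau)g^2+2M(\tau)C(w)+2\big(\zeta(\sigma)-\zeta(\tau)\big)C(w)\Big).
\]
Fubini's theorem and $(mJ)'=MJ$ then give
\begin{equation}\label{Pterm}
\int_\Omega\frac{|\nabla P|^2}{g^2}\geqslant\int_\Omega\zeta(\sigma)g^2+2\int_0^\rho c\,\xi N\,dr+\int_0^\rho\big(2mc\,\xi-\beta\bar g^2\big)J\,dr.
\end{equation}

\smallskip\noindent\textbf{Step 3: The level sets of $w$.}
By Fubini's theorem and \eqref{avg},
\[
\int_\Omega c(\tau)(-\Delta w)=\int_0^\rho(-c')\varphi J\,dr.
\]
Put $\cH=\langle|\nabla_Tg|^2/d+g^2H^2\rangle^{1/2}$. Then $\langle gH\rangle\leqslant\cH$, so the last integrand in \eqref{boch} has level average at least $d(\cH-c)^2-dc^2-d\bar g^2$. Combining \eqref{boch} and \eqref{Pterm}, we obtain
\begin{equation}\label{withL}
\int_\Omega(\Delta u)^2\geqslant\int_\Omega\zeta(\sigma)g^2+2\int_0^\rho c\,\xi N\,dr+\int_0^\rho L_0J\,dr,
\end{equation}
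where
\[
L_0=2mc\,\xi-2c'\varphi-(\beta+d)\bar g^2-nc^2+d(\cH-c)^2.
\]
Write $x=r\eta\geqslant1$. By \eqref{cdef} and \eqref{avg},
\[
2mc\,\xi=-r(c^2)'-2rcs,\qquad-2c'\varphi=\frac{2m}r\bar g^2+2s\varphi.
\]
Furthermore,
\[
-\int_0^\rho r(c^2)'J\,dr=\int_0^\rho(1+d\,x)c^2J\,dr,\qquad\frac{2m}r-\beta-d=-d\Big(1-\frac1x\Big)\eta^2.
\]
Hence in \eqref{withL} we may replace $L_0$ by
\[
L=2s(\varphi-rc)+d\Big[(\cH-c)^2+(x-1)c^2-\Big(1-\frac1x\Big)\eta^2\bar g^2\Big].
\]

Apply Proposition \ref{pMS} on $\Sigma_r$ with $f=\sqrt g$. Since $(|\Sp^d|/|\Sigma_r|)^{2/d}=\vartheta^{2/d}/\psi^2\geqslant\vartheta^2/\psi^2$, it gives
\[
\cH\geqslant\cH_0:=\bar g\,\big(1+\vartheta^2/\psi^2\big)^{1/2}.
\]
Note that $\eta^2\bar g^2=\cH_0^2+(1-\vartheta^2)\bar g^2/\psi^2$. We claim that
\[
(\cH-c)^2+(x-1)c^2-\Big(1-\frac1x\Big)\cH_0^2\geqslant(x-1)\Big(c-\frac{\cH_0}x\Big)^2.
\]
With $\cH_0$ in place of $\cH$, the left side equals $x(c-\cH_0/x)^2$. If $\cH_0\geqslant c$, passing from $\cH_0$ to $\cH$ only increases it. If $\cH_0<c$, we lose at most $(c-\cH_0)^2\leqslant(c-\cH_0/x)^2$. This proves the claim. Finally $1-1/x\leqslant r^2/3\leqslant\psi^2/3$, and so
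\begin{equation}\label{Lbound}
L\geqslant-\frac d3(1-\vartheta^2)\bar g^2+E,\qquad E:=2s(\varphi-rc)+d(x-1)\Big(c-\frac{\cH_0}x\Big)^2.
\end{equation}

\smallskip\noindent\textbf{Step 4: $E\geqslant0$ almost everywhere.}
This is clear if $s=0$ or $\varphi\geqslant rc$. Otherwise put $\gamma=rc$ and $K=d(x-1)/r^2$. Then $\gamma>\varphi\geqslant\bar g\geqslant\xi$. By \eqref{contact} and \eqref{pbounds}, $2s\leqslant K(\gamma-\xi)$. Also $\cH_0/x\leqslant\bar g/r<c$. Using $\bar g^2=\xi\varphi$, we find
\[
E\geqslant K\big[(\gamma-\xi)(\varphi-\gamma)+(\gamma-\bar g)^2\big]=K\gamma\big(\sqrt\varphi-\sqrt\xi\big)^2\geqslant0.
\]

Since $d\geqslant3$, we have $\zeta>d^2/4\geqslant d/3+1$. Therefore
\[
\zeta(\sigma)g^2-\frac d3(1-\vartheta^2)g^2\geqslant\zeta(\sigma)\vartheta^2g^2+(1-\vartheta^2)g^2.
\]
The lemma follows from \eqref{withL}, \eqref{Lbound}, $N\geqslant0$ and $c\geqslant pv/r$.\qed

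\subsection{Proof of Lemma \ref{hardy}}

Put $\theta=\langle1/\zeta(\sigma)\rangle$. By the Cauchy--Schwarz inequality and \eqref{avg}, $\langle\zeta(\sigma)\vartheta^2g^2\rangle\geqslant\xi^2/\theta$. It is thus enough to show that
\begin{equation}\label{oneD}
k^4\int_0^\rho v^2J\,dr\leqslant\int_0^\rho\Big(\frac{\xi^2}\theta J+\frac{2p}r\,v\xi N\Big)dr.
\end{equation}
Define
\[
T(r)=\int_{\{\tau<r\}}\frac1{\zeta(\sigma)}=\int_0^r\theta J\,dr,\qquad T_0(r)=\int_0^r\frac J\zeta\,dr.
\]
By \eqref{HL}, $0<T\leqslant T_0$ on $(0,\rho]$. Hence there is a unique $\hat r=\hat r(r)\in(0,r]$ with $T_0(\hat r)=T(r)$.

\smallskip\noindent\textbf{Step 1: A lower bound for $N$.}
We claim that
\begin{equation}\label{Nbound}
\zeta(r)N(r)\geqslant\zeta_0^2\,V(r)\log\frac{V(r)}{V(\hat r)}.
\end{equation}
Fix $r$, and abbreviate $y=V(\hat r)/V(r)$ and $\ell=\zeta(r)/\zeta_0$.

The function $\phi(t)=t+\zeta_0\zeta(r)/t$ is at most $\zeta_0+\zeta(r)$ on $[\zeta_0,\zeta(r)]$, and at least this value for $t\geqslant\zeta(r)$. So, among sets of volume $V(r)$, the integral of $\phi(\zeta(\sigma))$ is smallest on $\{\sigma<r\}$. Comparing with $\{\tau<r\}$ gives
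\begin{equation}\label{N1}
N\geqslant\zeta_0\zeta(r)(T_0-T).
\end{equation}

Next, restrict $\zeta(\tau)$ and $\zeta(\sigma)$ to $\{\tau<r\}$, and let $f_0,f_1$ be their non-decreasing rearrangements on $(0,V(r))$. Then $\zeta_0\leqslant f_0\leqslant f_1$, $\int1/f_0=T_0$ and $\int1/f_1=T$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{N2}
N=\int(f_1-f_0)\geqslant\zeta_0^2\int\Big(\frac{f_1}{f_0^2}-\frac1{f_0}\Big)\geqslant\zeta_0^2\,\frac{T_0}T\,(T_0-T).
\end{equation}

As $\zeta$ increases, $T_0-T\geqslant(1-y)V(r)/\zeta(r)$ and $T\leqslant yV(r)/\zeta_0$. So \eqref{N1} and \eqref{N2} yield
\[
\zeta(r)N\geqslant\zeta_0^2V(r)(1-y)\max\Big\{\ell,\ 1+\frac{1/y-1}\ell\Big\}.
\]
The maximum is at least $y^{-1/2}$: if $\ell\leqslant y^{-1/2}$, the second entry is at least $y^{-1/2}+1-y^{1/2}$. Since $y^{-1/2}-y^{1/2}\geqslant\log(1/y)$, we get \eqref{Nbound}.

\smallskip\noindent\textbf{Step 2: A transported Riccati equation.}
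Let $Y=Z/U$ and $S(r)=\int_0^rY^2J\zeta^{-1}dr$. By \eqref{odes}, $(JY)'=k^4J+Y^2J/\zeta$, that is,
\[
JY=k^4V+S.
\]
Set $W(r)=k^4V(r)+S(\hat r)$. This function is Lipschitz, $W(0)=0$, and
\begin{equation}\label{Wder}
W'=k^4J+Y(\hat r)^2\theta J.
\end{equation}
Since $J(r)\geqslant J(\hat r)$ and $S\geqslant0$,
\[
W(r)-Y(\hat r)J(r)\leqslant k^4J(r)\big(b(r)-b(\hat r)\big).
\]
Concavity of $b$ and $b(0)=0$ give $b(r)-b(\hat r)\leqslant(r-\hat r)b(r)/r$. Monotonicity of $b$ gives
\[
J(r)(r-\hat r)\leqslant V(r)\int_{\hat r}^r\frac{dt}{b(t)}=V(r)\log\frac{V(r)}{V(\hat r)}.
\]
With \eqref{Nbound} and \eqref{pbounds}, we conclude that
\begin{equation}\label{Wbound}
W-Y(\hat r)J\leqslant\frac{k^4}{\zeta_0^2}\,\frac{\zeta b}r\,N\leqslant\frac pr\,N.
\end{equation}
Finally, $Wv^2$ vanishes at $0$ and at $\rho$. By \eqref{Wder} and \eqref{Wbound},
\begin{align*}
k^4\int_0^\rho v^2J\,dr&=\int_0^\rho\big(2Wv\xi-Y(\hat r)^2\theta v^2J\big)dr\\
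&\leqslant\int_0^\rho\Big(\big(2Y(\hat r)v\xi-Y(\hat r)^2\theta v^2\big)J+\frac{2p}r\,v\xi N\Big)dr.
\end{align*}
The coefficient of $J$ in the last integral is at most $\xi^2/\theta$. This proves \eqref{oneD}.\qed

\subsection{Proof of Theorem \ref{main}}\label{ss:end}

Lemmas \ref{energy} and \ref{hardy} show that, for a bounded connected smooth domain with $|\Omega|<V(R(k))$,
\begin{equation}\label{final}
\big(\Gamma(\Omega)-k^4\big)\int_\Omega u^2\geqslant\int_\Omega(1-\vartheta^2)g^2\geqslant0.
\end{equation}

Now let $\Omega$ be any nonempty open set of finite volume, and choose $k$ with $|\Omega|=V(R(k))$. Each $f\in C_0^\infty(\Omega)$ is supported in a smooth open set $\Omega'\Subset\Omega$. Applying \eqref{final} to every component of $\Omega'$, we get $\int(\Delta f)^2\geqslant k^4\int f^2$. Together with \eqref{upper}, this gives
\[
\Gamma(\Omega)\geqslant k^4\geqslant\Gamma(\Omega^\sharp).
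\]
The theorem is proved.\qed

\smallskip
Taking $\Omega$ to be a ball shows that $\Gamma(B_{R(k)})=k^4$. In particular $k\mapsto R(k)$ is injective, hence a decreasing homeomorphism of $(d/2,\infty)$ onto $(0,\infty)$.

\section{Equality and the Euclidean limit: Proof of Theorem \ref{rigid} and Corollary \ref{euclid}}\label{s:eq}

\subsection{Proof of Theorem \ref{rigid}}

Let $|\Omega|=V(R(k_0))$ and $\Gamma(\Omega)=k_0^4$, and let $u$ be a first eigenfunction. Inequality \eqref{final} holds for all $k\in(d/2,k_0)$, and $\vartheta$ does not depend on $k$. Letting $k\uparrow k_0$, we find that $\vartheta=1$ almost everywhere. By the equality case of the isoperimetric inequality, $\{|u|>t\}$ is a ball for almost every $t\in(0,\max|u|)$. These balls are nested, and their union is $\Omega$ up to a null set. Since $\Omega$ is bounded and smooth, it is a ball.\qed

\subsection{Proof of Corollary \ref{euclid}}

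As $k\to\infty$, the functions $j(\cdot/k)$ and $i(\cdot/k)$ converge in $C^2_{\rm loc}$ to the radial solutions of $\Delta f=\mp f$ in $\R^n$. Hence $kR(k)$ tends to the first positive zero $\ell_n$ of their Wronskian, which is simple. As in \eqref{upper}, the Euclidean ball of radius $\rho$ has fundamental tone at most $(\ell_n/\rho)^4$.

Let $\Omega\subset\R^n$ have the volume of this ball, and let $f\in C_0^\infty(\Omega)\setminus\{0\}$. Regard $f(\cdot/\varepsilon)$ as a function on $\Hy^n$ in normal coordinates. For small $\varepsilon$, it is supported in an open set of volume less than $V(\varepsilon\rho)$. By Theorem \ref{main}, its Rayleigh quotient is at least $k_\varepsilon^4$, where $R(k_\varepsilon)=\varepsilon\rho$. Multiplying by $\varepsilon^4$ and letting $\varepsilon\to0$, we obtain
\[
\int_{\R^n}(\Delta f)^2\geqslant\Big(\frac{\ell_n}\rho\Big)^4\int_{\R^n}f^2.
\]
This proves \eqref{RE}.\qed

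\end{document}
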